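# The Bethe approximation of log-supermodular models is exact up to O(1/girth)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every log-supermodular factor model with $n$ binary variables and girth $g$ satisfies $Z_B\le Z\le e^{90n/g}Z_B$, where $Z_B$ is the Bethe partition function. The lower bound is Ruozzi's. The upper bound needs no assumption on degrees, symmetry, fields or interaction strengths, and it is optimal up to the constant 90. For bounded degrees and interactions, the error per variable is exponentially small in $g$. This determines the limiting free energy of Mészáros's biregular model for every concave potential, and it proves the Bethe prediction for the ferromagnetic Potts model on irregular locally tree-like graphs. We also prove that the free energy converges under Benjamini–Schramm convergence, with no girth assumption.

## 1. Introduction

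A *factor graph* $G$ is a finite simple bipartite graph on variable nodes $V$ and factor nodes $\mathcal A$. Put $n=|V|$, and let $d_i$ be the degree of $i\in V$. Each $a\in\mathcal A$ carries a weight $\psi_a:\{0,1\}^{\partial a}\to[0,\infty)$. Set
$$\psi(x)=\prod_a\psi_a(x_{\partial a}),\qquad Z=\sum_{x\in\{0,1\}^V}\psi(x),$$
and assume $Z>0$. The model is *log-supermodular* if
$$\psi_a(x\vee y)\,\psi_a(x\wedge y)\ge\psi_a(x)\,\psi_a(y)\qquad\text{for all }a,x,y.$$
This allows hard constraints and external fields of either sign.

A *pseudomarginal* $\tau$ consists of laws $\tau_i$ on $\{0,1\}$ and $\tau_a$ on $\{0,1\}^{\partial a}$ such that $\tau_a$ has marginal $\tau_i$ at each $i\in\partial a$. With $H$ denoting Shannon entropy, define
$$H_B(\tau)=\sum_aH(\tau_a)-\sum_i(d_i-1)H(\tau_i),\qquad 
\log Z_B=\max_\tau\Big\{H_B(\tau)+\sum_a\mathbb E_{\tau_a}\log\psi_a\Big\}.$$
The *Bethe prediction* says that $\log Z=\log Z_B+o(n)$ on locally tree-like graphs.

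### Previous results

Ruozzi [17] proved $Z\ge Z_B$ for all log-supermodular models. Matching upper bounds at all temperatures were known for particular models.

- Dembo and Montanari [5] and Dembo, Montanari and Sun [7] treated the ferromagnetic Ising model with a constant field on locally tree-like graphs.
- Sly and Sun [18] treated homogeneous two-spin models on regular graphs, assumed bipartite in the antiferromagnetic case.
- The ferromagnetic Potts model on regular graphs was solved by Dembo, Montanari, Sly and Sun [6], by Bencs, Borbényi and Csikvári [1], and by Can and van der Hofstad [3]. On irregular graphs, [3] reduces it to an Ising model with degree-dependent fields. The limit is obtained there when these fields have a common sign, and the mixed-sign case is left open.
- Mészáros [15] considered $(d,k)$-biregular factor graphs with $\psi_a(x)=e^{-\beta h(|x|)}$, where $|x|=\sum_ix_i$ and $h$ is concave and symmetric. His main theorem states that the free energy converges to a Bethe value along large girth sequences. His argument needs the phase transition to be continuous. Section 5 shows that this can fail, and that his formula for the limit then needs correction.

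Two recent papers are related. Dong and Jain [8] found optimal girth-dependent bounds for the Bethe approximation of the permanent, a model outside our class. Liu and Yin [13] gave a subexponential approximation algorithm for log-supermodular partition functions, based on a concave relaxation that we use in Section 6.

To my knowledge, neither the Bethe prediction nor the existence of the limiting free energy was known for general log-supermodular models, even with bounded degrees.

### New results

**Theorem A.** Consider any log-supermodular model.

1. If $G$ has girth at least $g$, then
$$0\le\log Z-\log Z_B\le\frac{90\,n}{g}.$$
If $G$ has girth at least $g$ only after deleting $r$ variable nodes, the upper bound becomes $90n/g+r\log2$.

2. Suppose all weights are positive. Suppose that for each $a$ and $i\in\partial a$, the numbers $\log\frac{\psi_a(x_i=1,\,y)}{\psi_a(x_i=0,\,y)}$, for $y\in\{0,1\}^{\partial a\setminus i}$, lie in an interval of length $J$. Put $\theta=\tanh(J/4)$ and $D=\frac1n\sum_id_i^2$. If $R\ge1$ is an integer and the girth exceeds $4R$, then
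$$0\le\log Z-\log Z_B\le\tfrac32\,n\,(D\theta^R)^{1/3}.$$

Part 1 proves the Bethe prediction for every sequence of log-supermodular models in which, for each $g$, only $o(n)$ variables lie on cycles shorter than $g$.

The order $n/g$ is optimal. For a cycle with $n=g/2$ variables joined by equality constraints, $Z=2$ and $Z_B=1$. So the best constant lies between $2\log2$ and $90$. We do not determine it.

For Mészáros's model, let $H_2$ be the binary entropy function and put
$$P(t)=\log\sum_{s=0}^k\binom ks e^{-\beta h_s+st},\qquad m(t)=\frac{P'(t)}k,$$
$$\Psi(t)=\frac dkP(t)-d\,t\,m(t)-(d-1)H_2(m(t)).$$

**Theorem B.** Let $d,k\ge2$ and $\beta\ge0$, and let $h_0,\dots,h_k$ be any concave sequence. Every $(d,k)$-biregular factor graph of girth at least $g$ satisfies, for each integer $1\le R<g/4$,
$$0\le\frac{\log Z}{n}-\max_{t\in\mathbb R}\Psi(t)\le\min\Big\{\frac{90}g,\ \frac32(d^2\theta^R)^{1/3}\Big\},$$
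where $\theta=\tanh\big(\beta(h_1-h_0+h_{k-1}-h_k)/4\big)$.

Symmetry of $h$ is not required, so external fields are included. The convergence is uniform in $\beta,h,d,k$. For fixed parameters it is exponentially fast in the girth, even at a phase transition.

The existence of the limit does not require large girth. A sequence of models *converges locally* (in the Benjamini–Schramm sense) if, for every radius, the law of the ball around a uniformly random variable converges in total variation. Balls are taken up to rooted, weight-preserving isomorphism. Local convergence of graphs is defined in the same way. For positive weights put
$$L_i=\sum_{a\in\partial i}\max_y\Big|\log\frac{\psi_a(x_i=1,\,y)}{\psi_a(x_i=0,\,y)}\Big|.$$

**Theorem C.**

1. The free energy $\frac1n\log Z$ converges along every locally convergent sequence of positive log-supermodular models, normalized by $\psi_a(0)=1$, for which $L_i$ at a uniformly random variable is uniformly integrable.

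2. Fix real numbers $q\ge1$ and $w>0$. The random cluster free energy $\frac1n\log\sum_{A\subseteq E}q^{\operatorname{comp}(A)}w^{|A|}$ converges along every locally convergent sequence of graphs with uniformly integrable degrees. Here $\operatorname{comp}(A)$ is the number of components of $(V,A)$.

For a simple graph on $n$ vertices, the Potts partition function is
$$Z^{\rm P}=\sum_{\sigma\in[q]^V}\exp\Big(\beta\sum_{uv\in E}\mathbf 1\{\sigma_u=\sigma_v\}+B\sum_v\mathbf 1\{\sigma_v=1\}\Big).$$
Define $Z_B^{\rm P}$ as above, with alphabet $[q]$.

**Corollary D.** Let $q\ge2$ be an integer and let $\beta,B\ge0$. If the graph has girth at least $g$ after deleting $r$ vertices, then
$$|\log Z^{\rm P}-\log Z_B^{\rm P}|\le(45+\log q)\frac ng+r\log(2q).$$
Along any sequence with uniformly integrable degrees that converges locally to a random tree, $\frac1n\log Z^{\rm P}$ and $\frac1n\log Z^{\rm P}_B$ converge to the same limit.

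### Method

We reveal a sample gradually through Gaussian noise. This is stochastic localization [10], in the form described in [9]. It bounds the difference between entropy and Bethe entropy by the cycle ranks of sets of strongly correlated variables (Proposition 3). Small sets have small cycle rank when the girth is large. After a small change of external field, positive correlations force the relevant sets to be small on average. Combining positive correlations with a perturbation of the field is an idea familiar from Chatterjee [4].

We use the FKG inequality [11] throughout: under a log-supermodular probability measure on $\{0,1\}^V$, increasing functions have nonnegative covariance.

## 2. Cycle rank and girth

The *cycle rank* of a multigraph is its number of edges, minus its number of vertices, plus its number of components. For $U\subseteq V$, let $N(U)$ be the set of adjacent factors, and let $c(U)$ be the cycle rank of the subgraph induced by $U\cup N(U)$. Then
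$$\mathbf 1\{U\ne\emptyset\}+\sum_{i\in U}(d_i-1)-|N(U)|\le c(U).\tag{1}$$

The next estimate is elementary. See [2] for finer relations between girth and cycle rank.

**Lemma 1.** If $\lambda\ge1$ is an integer and $G$ has girth at least $32\lambda$, then $c(U)\le(|U|/\lambda)^{5/4}$ for all $U\subseteq V$.

*Proof.* Contract each factor of $N(U)$ into one of its neighbours in $U$. This gives a multigraph $\Gamma$ on $U$ with cycle rank $c(U)$. A cycle of length $\ell$ in $\Gamma$ lifts to a cycle of $G$ with at most $\ell$ variable nodes. Hence $\Gamma$ has girth at least $16\lambda$.

Discard the components of $\Gamma$ that are trees. Every remaining component has at least $\lambda$ vertices. Cover the remaining vertices by vertex-disjoint subtrees with at least $\lambda$ vertices each, using as many subtrees as possible. Their number $M$ is at most $|U|/\lambda$. No subtree contains a path on $2\lambda$ vertices, since deleting the middle edge of that path would split it into two admissible subtrees.

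Contract the subtrees to obtain a multigraph $\Gamma'$ with $M$ vertices and cycle rank $c(U)$. A cycle of length $\ell\ge1$ in $\Gamma'$ lifts to a cycle of $\Gamma$ with at most $\ell(2\lambda-1)$ vertices. So $\Gamma'$ is simple and has girth at least $9$.

Consider a subgraph of $\Gamma'$ with minimum degree $\delta\ge1$. The non-backtracking walks of length four from a fixed vertex have distinct endpoints, so $(\delta-1)^4\le M$. We can therefore delete the vertices of $\Gamma'$ one at a time so that each has degree at most $M^{1/4}+1$ when deleted. Each deletion lowers the cycle rank by at most $M^{1/4}$. Thus $c(U)\le M^{5/4}$. ∎

## 3. An entropy inequality

In this section $\nu$ is an arbitrary probability measure on $\{0,1\}^V$, and $X\sim\nu$. Write $H_B(\nu)$ for the Bethe entropy of its marginals, and put
$$\kappa(\nu)=\frac1n\operatorname{Var}(|X|).$$

Let $Y_t=tX+W_t$, where $W$ is an independent standard Brownian motion in $\mathbb R^V$. The conditional law of $X$ given $(Y_s)_{s\le t}$ is
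$$\nu_t(x)\propto\nu(x)\exp\Big(\sum_j(Y_{t,j}-t/2)\,x_j\Big).\tag{2}$$
It has the same support as $\nu$. We write $\mathbb E_t,\operatorname{Var}_t,\operatorname{Cov}_t$ for moments under $\nu_t$. Suppressing $t$ from the notation, put
$$C_{ij}=\operatorname{Cov}_t(x_i,x_j),\qquad \chi_j=\sum_iC_{ij},$$
$$Q_j(A)=\operatorname{Var}_t\big(\mathbb E_t[x_j\mid x_A]\big)\quad(A\subseteq V),\qquad Q_{ij}=Q_j(\{i\}).$$
If $X_i$ is constant, then $Q_{ij}=C_{ij}=0$. Otherwise $Q_{ij}=C_{ij}^2/C_{ii}$.

For a family of processes $(u_j)_{j\in V}$, write
$$\langle u_j\rangle=\frac12\,\mathbb E\int_0^\infty\sum_{j\in V}u_j(t)\,dt.$$
The bracket always sums over the index $j$.

**Lemma 2.** For all $A\subseteq V$, $i\in V$ and $\delta>0$,
$$\langle Q_j(A)\rangle=H(X_A),\tag{3}$$
$$\langle\chi_j^2\rangle=\tfrac12\,n\,\kappa(\nu),\tag{4}$$
$$\big\langle(Q_{ij}-C_{ij}^2/\delta)_+\big\rangle\le2\delta.\tag{5}$$

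*Proof.* For any function $\varphi$, the process $M_t=\mathbb E_t\varphi$ is a bounded continuous martingale. It converges to $\varphi(X)$ because $Y_t/t\to X$. By (2), its derivative with respect to $Y_{t,j}$ is $\operatorname{Cov}_t(\varphi,x_j)$. Hence its quadratic variation satisfies
$$d[M]_t=\sum_j\operatorname{Cov}_t(\varphi,x_j)^2\,dt.$$
Taking $\varphi(x)=|x|$ gives (4).

Now let $\varphi$ be the indicator of an event of probability $p\in(0,1)$, so that $0<M_t<1$ for all finite $t$. Let $\Theta$ be convex and continuous on $[0,1]$ and $C^2$ on $(0,1)$, with $\Theta(0)=\Theta(1)=0$. Itô's formula gives
$$\big\langle\Theta''(M_t)\operatorname{Cov}_t(\varphi,x_j)^2\big\rangle=-\Theta(p).\tag{6}$$
To justify this, stop $M$ when it leaves $[\varepsilon,1-\varepsilon]$ and let $\varepsilon\to0$, using monotone and bounded convergence.

For (3), take $\Theta(u)=u\log u$ and $\varphi=\mathbf 1\{x_A=y\}$. Sum over the values $y$ of positive probability, using
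$$Q_j(A)=\sum_y\frac{\operatorname{Cov}_t(\mathbf 1\{x_A=y\},x_j)^2}{\nu_t(x_A=y)}.$$
If $X_A$ is constant, both sides of (3) vanish.

For (5), we may assume that $X_i$ is not constant. Take $\varphi=x_i$ and
$$\Theta(p)=-\int_0^1\min(p,u)\,(1-\max(p,u))\Big(\frac1{u(1-u)}-\frac1\delta\Big)_+du.$$
Then $\Theta''(p)=\big(\frac1{p(1-p)}-\frac1\delta\big)_+$, so the left sides of (5) and (6) agree. Since $\min(p,u)(1-\max(p,u))\le u(1-u)$, the function $\Theta$ is continuous on $[0,1]$, and
$$-\Theta(p)\le\int_0^1\Big(1-\frac{u(1-u)}\delta\Big)_+du\le2\int_0^\infty\Big(1-\frac u{2\delta}\Big)_+du=2\delta.\qquad∎$$

Define the random, time-dependent sets
$$U_j(s)=\{i\in V:Q_{ij}>s\},\qquad s>0.$$

**Proposition 3.** For every factor graph and every $\nu$,
$$H(\nu)-H_B(\nu)\le\Big\langle\int_0^\infty c(U_j(s))\,ds\Big\rangle.$$

*Proof.* By (3),
$$H(\nu)-H_B(\nu)=\Big\langle Q_j(V)+\sum_i(d_i-1)Q_{ij}-\sum_aQ_j(\partial a)\Big\rangle.$$
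The quantity $Q_j(A)$ increases with $A$, and $Q_j(V)=Q_{jj}$. Therefore $Q_j(V)=\max_iQ_{ij}$ and $Q_j(\partial a)\ge\max_{i\in\partial a}Q_{ij}$. So the expression inside the bracket is at most
$$\int_0^\infty\Big(\mathbf 1\{U_j(s)\neq\emptyset\}+\sum_{i\in U_j(s)}(d_i-1)-|N(U_j(s))|\Big)ds.$$
Now apply (1). ∎

## 4. Proof of Theorem A

The lower bounds are Ruozzi's theorem. For the upper bounds, we first reduce to measures with small $\kappa$. For $y\in\mathbb R$ let $\mu_y(x)\propto\psi(x)e^{y|x|}$. These measures are log-supermodular.

**Lemma 4.** Let $\omega$ be a nondecreasing concave function such that $H(\mu_y)-H_B(\mu_y)\le n\,\omega(\kappa(\mu_y))$ for all $y$. Then for every $b>0$,
$$\frac{\log Z-\log Z_B}n\le\frac b8+\omega\Big(\frac1{2b}\Big).$$

*Proof.* Let $\Lambda(y)=\log\sum_x\psi(x)e^{y|x|}$. Then $0\le\Lambda'\le n$ and $\Lambda''(y)=n\kappa(\mu_y)\ge0$, so $\int_{\mathbb R}\Lambda''\le n$. Also
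$$H(\mu_y)+\mathbb E_{\mu_y}\log\psi=\Lambda(y)-y\Lambda'(y)=\log Z-\int_0^ys\Lambda''(s)\,ds.$$
The marginals of $\mu_y$ form a pseudomarginal, so $\log Z_B\ge H_B(\mu_y)+\mathbb E_{\mu_y}\log\psi$. Consequently
$$\log Z-\log Z_B\le\int_0^ys\Lambda''(s)\,ds+n\,\omega\big(\Lambda''(y)/n\big).$$
Average over $y\in[-b,b]$. The first term averages to
$$\frac1{2b}\int_{-b}^b|s|(b-|s|)\Lambda''(s)\,ds\le\frac{bn}8.$$
By Jensen's inequality, the second averages to at most $n\,\omega(1/(2b))$. ∎

### The universal bound

**Proposition 5.** Let $\nu$ be log-supermodular and put $\kappa=\kappa(\nu)$. If $\lambda\ge1$ is an integer and $G$ has girth at least $32\lambda$, then
$$H(\nu)-H_B(\nu)\le\tfrac52\,n\,\kappa^{1/4}\lambda^{-5/4}.$$

*Proof.* By (2), each $\nu_t$ is log-supermodular, so $C_{ij}\ge0$. For real $K>0$ put
$$\mathcal T(K)=\Big\langle\int_0^\infty(|U_j(s)|-K)_+\,ds\Big\rangle.$$
We claim that
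$$\mathcal T(K)\le n\min\{1,\sqrt{\kappa/K}\}.\tag{7}$$
The first bound follows from (3), since $\mathcal T(K)\le\sum_i\langle Q_{ij}\rangle=\sum_iH(X_i)\le n$.

For the second bound, fix $j$ and $t$. If $\chi_j=0$, all the sets $U_j(s)$ are empty. Otherwise put $\rho_i=(1-KC_{ij}/\chi_j)_+\in[0,1]$. Then $\rho_iC_{ij}\le\chi_j/(4K)$, and $\sum_{i\in U}\rho_i\ge(|U|-K)_+$ for every $U\subseteq V$. Hence, for any $\delta>0$,
$$\int_0^\infty(|U_j(s)|-K)_+\,ds\le\sum_i\rho_iQ_{ij}\le\sum_i(Q_{ij}-C_{ij}^2/\delta)_++\frac{\chi_j^2}{4K\delta}.$$
By (4) and (5), $\mathcal T(K)\le2\delta n+n\kappa/(8K\delta)$. Taking the infimum over $\delta$ proves (7).

For every $N\ge0$ we have $N^{5/4}=\frac5{16}\int_0^\infty(N-K)_+K^{-3/4}\,dK$. So (7) gives
$$\Big\langle\int_0^\infty|U_j(s)|^{5/4}ds\Big\rangle\le\frac{5n}{16}\int_0^\infty\min\{1,\sqrt{\kappa/K}\}\,K^{-3/4}\,dK=\frac52\,n\,\kappa^{1/4}.$$
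Proposition 3 and Lemma 1 complete the proof. ∎

*Proof of Theorem A(1).* Point masses are pseudomarginals, so $Z_B\ge\max_x\psi(x)\ge2^{-n}Z$. This settles the case $g<128$, because $128\log2<90$.

For $g\ge128$, take $\lambda=\lfloor g/32\rfloor\ge g/40$. Proposition 5 and Lemma 4 with $b=8/\lambda$ give
$$\frac{\log Z-\log Z_B}n\le\frac1\lambda+\frac52\Big(\frac\lambda{16}\Big)^{1/4}\lambda^{-5/4}=\frac9{4\lambda}\le\frac{90}g.$$

If $r$ variables must be deleted, fix their values so that the resulting partition function $Z'$ is at least $2^{-r}Z$. The resulting model is log-supermodular and has girth at least $g$. Its pseudomarginals extend by point masses to pseudomarginals of the original model with the same Bethe value. Hence $Z_B'\le Z_B$, and $Z\le2^re^{90n/g}Z_B$. ∎

### The exponential bound

*Proof of Theorem A(2).* Take $\nu=\mu_y$ and put $\kappa=\kappa(\nu)$. By (2), each $\nu_t$ is the original model with additional external fields. We first show that
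$$C_{ij}\le\theta^R\chi_j\qquad\text{whenever }\operatorname{dist}_G(i,j)\ge2R.\tag{8}$$

The ball of radius $2R$ around $i$ is a tree. Let $S$ be the set of variables at distance exactly $2R$ from $i$, and put $\varphi(x_S)=\mathbb E_t[x_i\mid x_S]$. Fix $s\in S$ and the values of the other variables in $S$. Let $s=i_0,i_1,\dots,i_R=i$ be the variables on the path from $s$ to $i$. Given $x_s$, their values form a two-state Markov chain whose transition matrices do not depend on $x_s$.

Let $a$ be the factor between $i_{\ell-1}$ and $i_\ell$. Given $x_{i_{\ell-1}}=e$, the log-odds of $x_{i_\ell}$ have the form
$$\text{const}+\log\frac{\sum_z\pi(z)\psi_a(e,1,z)}{\sum_z\pi(z)\psi_a(e,0,z)}.$$
Here $z$ ranges over the values of the other variables of $a$, and neither the constant nor the weight $\pi\ge0$ depends on $e$. The fraction is a weighted average of the ratios $\psi_a(e,1,z)/\psi_a(e,0,z)$. So changing $e$ changes the log-odds by at most $J$, and the probability by at most $\tanh(J/4)=\theta$.

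These differences multiply along a two-state chain. Hence changing $x_s$ changes $\varphi$ by at most $\theta^R$, and the function $\theta^R\sum_{s\in S}x_s-\varphi$ is increasing. The Markov property and FKG, used as in Newman [16], now give
$$C_{ij}=\operatorname{Cov}_t(\varphi,x_j)\le\theta^R\sum_{s\in S}C_{sj}\le\theta^R\chi_j.$$
This proves (8).

Fix $j$, and call $i$ *far* if $\operatorname{dist}_G(i,j)\ge2R$. The edges at variables that are not far form a forest. So $c(U)\le\sum_{i\in U\text{ far}}d_i$ for every $U$. By (8), for any $\delta>0$,
$$\int_0^\infty c(U_j(s))\,ds\le\sum_{i\text{ far}}d_iQ_{ij}\le\sum_{i:\,d_i>0}d_i\Big(Q_{ij}-\frac{C_{ij}^2}{\delta d_i}\Big)_++\frac{\theta^R\chi_j^2}\delta.$$
Proposition 3, (4) and (5) give
$$H(\nu)-H_B(\nu)\le\inf_{\delta>0}\Big(2\delta Dn+\frac{\theta^Rn\kappa}{2\delta}\Big)=2n\sqrt{D\theta^R\kappa}.$$
Apply Lemma 4 with $b=8(D\theta^R)^{1/3}$, or let $b\to0$ if this number is zero. The resulting bound is $\frac32(D\theta^R)^{1/3}$. ∎

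## 5. Biregular graphs

*Proof of Theorem B.* Concavity of $h$ makes $e^{-\beta h(|x|)}$ log-supermodular, and we may take $J=\beta(h_1-h_0+h_{k-1}-h_k)$. By Theorem A, it suffices to show that $\log Z_B=n\max\Psi$.

The function $m$ is an increasing bijection from $\mathbb R$ to $(0,1)$, with $m'>0$. Differentiation gives $\Psi'(t)=m'(t)F(t)$, where
$$F(t)=(d-1)\log\frac{m(t)}{1-m(t)}-dt=-t+(d-1)\log\frac{\sum_s\binom{k-1}se^{-\beta h_{s+1}+st}}{\sum_s\binom{k-1}se^{-\beta h_s+st}}.$$
Since $F(t)+t$ is bounded, $\Psi$ attains its maximum, and it does so at a zero of $F$.

The pseudomarginal with $\tau_a(x)\propto e^{-\beta h(|x|)+t|x|}$ and $\tau_i(1)=m(t)$ has Bethe value $n\Psi(t)$. Thus $\log Z_B\ge n\max\Psi$.

For the reverse inequality, define
$$\widetilde P(t_1,\dots,t_k)=\log\sum_{x\in\{0,1\}^k}e^{-\beta h(|x|)+\sum_it_ix_i}.$$
This function is symmetric. Its mixed second derivatives are covariances, which are nonnegative by FKG, so it is supermodular on $\mathbb R^k$.

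Take the $k$ cyclic shifts of $(t_1,\dots,t_k)$. Sort them coordinatewise by repeatedly replacing two consecutive vectors with their minimum and maximum. No step decreases the sum of the values of $\widetilde P$, and the process ends with the $k$ constant vectors $(t_i,\dots,t_i)$. Hence
$$\widetilde P(t_1,\dots,t_k)\le\frac1k\sum_iP(t_i).$$

Let $\tau$ be a pseudomarginal. By continuity we may assume that $0<\tau_i(1)<1$ for all $i$. Choose $t_i$ with $m(t_i)=\tau_i(1)$. The Gibbs variational inequality gives
$$H(\tau_a)+\mathbb E_{\tau_a}\log\psi_a\le\widetilde P\big((t_i)_{i\in\partial a}\big)-\sum_{i\in\partial a}t_im(t_i)\le\sum_{i\in\partial a}\Big(\frac{P(t_i)}k-t_im(t_i)\Big).$$
Summing over $a$ shows that the Bethe value of $\tau$ is at most $\sum_i\Psi(t_i)\le n\max\Psi$. ∎

**Comparison with [15].** Our $F(t)$ is the function $F(\beta,t)$ of [15]. At its zeros, $\Psi(t)$ equals the quantity $\Phi(\beta,t)$ defined there. Lemma 2 of [15], in the version of November 2020, asserts that $F$ has at most one positive zero when $h$ is symmetric. This is not always true.

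Take $d=3$, $k=8$, $h_0=h_8=0$, $h_1=\dots=h_7=1$ and $e^\beta=10$. With $p=e^t/(1+e^t)$,
$$F(t)=-t+2\log\frac{1+9p^7}{1+9(1-p)^7}.$$
Here $F(0)=0$, $F'(0)=-11/137$, and $F(\log9)>2\log5-\log9>0$. Since $F(t)\to-\infty$ as $t\to\infty$, there are at least two positive zeros.

Because $F'(0)<0$, this $\beta$ lies below the threshold $\beta_c$ defined in [15, Section 3]. The formula there therefore gives the limit
$$\Psi(0)=\tfrac38\log27.4-2\log2<0.$$
This cannot be the limit, since the all-zero configuration shows that $Z\ge1$. Discontinuous transitions for this type of interaction have also been found in the physics literature [19]. Theorem B confirms the convergence claimed in [15] and gives the correct limit. It uses no result from that paper.

## 6. Convergence without a girth assumption

Let $I$ be a finite set, and let $f:\{0,1\}^I\to\mathbb R$ be supermodular with $f(0)=0$. We identify Boolean vectors with subsets of $I$, and put $Z_f=\sum_xe^{f(x)}$. The Lovász extension [14] of $f$ is
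$$\hat f(z)=\int_0^1f(\{i:z_i>\alpha\})\,d\alpha,\qquad z\in[0,1]^I.$$

Let $u_i$ be uniform on $[0,1]$ and let $\xi_i$ be standard logistic, all independent. Let $\mathcal F_i$ be generated by all the $u_j$, together with those $\xi_j$ for which $u_j\le u_i$. A random vector $z\in[0,1]^I$ is *adapted* if each $z_i$ is $\mathcal F_i$-measurable.

The next identity is due to Hazan and Jaakkola [12] for Boolean $z$, and to Liu and Yin [13] in the relaxed form. Our contribution in this section is to show that the relaxation can be solved locally.

**Lemma 6.** $\displaystyle\log Z_f=\max_{z\text{ adapted}}\mathbb E\big[\hat f(z)+\xi\cdot z\big]$.

*Proof.* Condition on $u$ and number $I$ in increasing order of $u_i$. Let $f_i(x_{\le i})=\log\sum_{x_{>i}}e^{f(x)}$. For real $\alpha,\alpha'$ we have $\mathbb E\max(\alpha,\alpha'+\xi_i)=\log(e^\alpha+e^{\alpha'})$. So every Boolean adapted $x$ satisfies
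$$\mathbb E[f_i(x_{\le i})+\xi_ix_i]\le\mathbb Ef_{i-1}(x_{<i}),$$
with equality when $x_i$ maximizes the expression in brackets. Summing over $i$ proves the identity over Boolean adapted vectors. For a general adapted $z$, the objective is the average over $\alpha\in[0,1]$ of its values at the Boolean adapted vectors $(\mathbf 1\{z_i>\alpha\})_i$. ∎

Given $z$, order $I$ by decreasing $z_i$, breaking ties with $u_i$. Let $S_i$ be the set of predecessors of $i$, and put
$$s_i(z)=f(S_i\cup\{i\})-f(S_i).$$
Adding the elements of a set $A$ in this order and using supermodularity gives $f(A)\le\sum_{i\in A}s_i(z)$, with equality for initial segments. Therefore
$$\hat f(z)=s(z)\cdot z,\qquad\hat f(y)\le s(z)\cdot y\quad\text{for all }y\in[0,1]^I.\tag{9}$$

Let $\tilde s(z)$ be a measurable function of $z$ and $u$ that satisfies $\|\tilde s(z)-s(z)\|_1\le\varepsilon$ and $|\tilde s_i(z)|\le L_i$. Fix an integer $T\ge1$ and put $\eta_i=1/((L_i+2)\sqrt T)$. Starting from $z^0=0$, define
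$$\gamma_i^t=\mathbb E[\tilde s_i(z^t)+\xi_i\mid\mathcal F_i],\qquad z_i^{t+1}=\Pi(z_i^t+\eta_i\gamma_i^t),\qquad\phi_i=\frac1T\sum_{t=0}^{T-1}\mathbb E[\gamma_i^tz_i^t],$$
where $\Pi$ is the projection onto $[0,1]$. Every $z^t$ is adapted.

**Lemma 7.** We have $|\phi_i|\le L_i+2$ and
$$\Big|\log Z_f-\sum_i\phi_i\Big|\le\varepsilon+\frac1{\sqrt T}\sum_i(L_i+2).$$

*Proof.* Since $\mathbb E\xi_i^2=\pi^2/3<4$, we have $\mathbb E(\gamma_i^t)^2\le(L_i+2)^2$. This gives the bound on $\phi_i$.

For any adapted $y$ we have $\mathbb E[\gamma^t\cdot y]=\mathbb E[(\tilde s(z^t)+\xi)\cdot y]$. Apply this to $z^t$ and to a maximizer $y$ in Lemma 6. By (9) and Lemma 6,
$$\mathbb E[\gamma^t\cdot z^t]-\varepsilon\le\log Z_f\le\mathbb E[\gamma^t\cdot y]+\varepsilon.\tag{10}$$

We now use the standard estimate for projected gradient ascent [21]. Since $\Pi$ is a contraction,
$$(z_i^{t+1}-y_i)^2\le(z_i^t-y_i)^2-2\eta_i\gamma_i^t(y_i-z_i^t)+\eta_i^2(\gamma_i^t)^2.$$
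Summing over $t$ and taking expectations gives
$$\frac1T\sum_{t<T}\mathbb E[\gamma_i^t(y_i-z_i^t)]\le\frac1{2\eta_iT}+\frac{\eta_i}2(L_i+2)^2=\frac{L_i+2}{\sqrt T}.$$
Sum over $i$ and combine with the average of (10) over $t$. ∎

*Proof of Theorem C.* (1) Take $I=V$, $f=\log\psi$, $\tilde s=s$ and $\varepsilon=0$. The value $s_i(z)$ depends only on the factors adjacent to $i$ and on the pairs $(z_j,u_j)$ with $j$ within distance $2$ of $i$. Conditioning on $\mathcal F_i$ integrates out those $\xi_j$ with $u_j>u_i$, so it does not enlarge a ball of dependence around $i$.

By induction, $\gamma_i^{t-1}$ and $z_i^t$ depend only on the weighted ball of radius $2t$ around $i$ and on the variables $(u_j,\xi_j)$ in that ball. The construction commutes with isomorphisms. Hence $\phi_i$ is a function of the isomorphism type of the weighted ball of radius $2T$.

For fixed $T$, local convergence and uniform integrability imply that $\frac1n\sum_i\phi_i$ converges. By Lemma 7, it differs from $\frac1n\log Z$ by $O(T^{-1/2})$, uniformly along the sequence. Letting $T\to\infty$ shows that $\frac1n\log Z$ is a Cauchy sequence.

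(2) Take $I=E$ and $f(A)=|A|\log w+(\operatorname{comp}(A)-n)\log q$. This function is supermodular because $q\ge1$, and
$$s_e(z)=\log w-\log q\cdot\mathbf 1\{e\text{ joins two different components of }(V,S_e)\}.$$
Fix an integer $K\ge1$. Define $\tilde s_e$ by requiring, inside the indicator, that at least one of the two components has at most $K$ vertices. This condition can be checked within distance $K$ of $e$.

Add the edges one at a time in the order given by $z$, and call a component *large* if it has more than $K$ vertices. Then $s_e\neq\tilde s_e$ only if $e$ merges two large components, which lowers the number of large components by one. That number increases only when two small components merge into a large one. This happens at most $n/K$ times, since the vertex sets involved are disjoint.

We may therefore take $\varepsilon=(n/K)\log q$ and $L_e=|\log w|+\log q$. As in part (1), $\phi_e$ depends on a ball whose radius is bounded in terms of $K$ and $T$. By uniform integrability of the degrees,
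$$\frac1n\sum_e\phi_e=\frac1{2n}\sum_v\sum_{e\ni v}\phi_e$$
converges. It differs from $\frac1n\log Z_f$ by $O(K^{-1}+T^{-1/2})$. The random cluster partition function is $q^nZ_f$, so letting $K,T\to\infty$ completes the proof. ∎

## 7. The Potts model

*Proof of Corollary D.* We use the rank-two comparison of [1, 3]. Put $w=e^\beta-1$ and
$$Z^{(2)}=\sum_{S\subseteq V}e^{B|S|}(q-1)^{n-|S|}(1+w)^{e(S)}\Big(1+\frac w{q-1}\Big)^{e(V\setminus S)},$$
where $e(S)$ counts the edges inside $S$. This is the partition function of a positive log-supermodular model. After deleting $r$ variables, its factor graph has girth at least $2g$. By Theorem A,
$$0\le\log Z^{(2)}-\log Z_B^{(2)}\le45n/g+r\log2.\tag{11}$$

Expanding over edge sets gives
$$Z^{\rm P}=\sum_{A\subseteq E}w^{|A|}\prod_C\big(e^{B|C|}+q-1\big),\qquad Z^{(2)}=\sum_{A\subseteq E}w^{|A|}\prod_C\big(e^{B|C|}+(q-1)^{|C|-e_A(C)}\big).$$
Here $C$ runs over the components of $(V,A)$, and $e_A(C)$ is the number of edges of $A$ in $C$. For a tree component the two factors agree. For any other component their ratio lies in $[1,q]$. Each such component either contains a deleted vertex or has at least $g$ vertices. Hence
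$$Z^{(2)}\le Z^{\rm P}\le q^{\,n/g+r}Z^{(2)}.\tag{12}$$

Vontobel's theorem [20] states that, for any finite alphabet,
$$Z_B(G)=\limsup_{M\to\infty}\big(\mathbb E\,Z(\widetilde G_M)\big)^{1/M},$$
where $\widetilde G_M$ is a uniformly random $M$-fold cover of $G$. Every $M$-fold cover of our graph has girth at least $g$ after deleting $Mr$ vertices. It therefore satisfies (12) with exponent $M(n/g+r)$. It follows that
$$Z_B^{(2)}\le Z_B^{\rm P}\le q^{\,n/g+r}Z_B^{(2)}.$$
Together with (11) and (12), this proves the stated inequality.

Finally, suppose the sequence converges locally to a random tree and has uniformly integrable degrees. For each fixed $g$ we can take $r=o(n)$. So $\log Z^{\rm P}$, $\log Z_B^{\rm P}$ and $\log Z^{(2)}$ differ by $o(n)$. The two-spin model has $L_i=O(1+\deg i)$. Normalizing its weights changes $\frac1n\log Z^{(2)}$ by an affine function of the average degree, which converges. Theorem C(1) therefore shows that $\frac1n\log Z^{(2)}$ converges. ∎
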